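\documentclass[twoside,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\def\g{\mathfrak{g}}
\def\eps{\varepsilon}
\def\ad{\operatorname{ad}}
\def\gr{\operatorname{gr}}
\def\dv{\operatorname{div}}
\def\hgt{\operatorname{ht}}
\def\End{\operatorname{End}}

\begin{document}
\title[Witt--Jacobson algebras]{Characteristic invariants for the
Witt--Jacobson algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the center of the universal enveloping algebra of the
Witt--Jacobson Lie algebra $W(n)$, for every $n\geq 3$ and every
characteristic $p>3$, by giving explicit generators. The center turns out to
be a complete intersection which is free over the $p$-center. The case $n=2$
was settled recently by Ma and Premet.
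\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be an algebraically closed field of characteristic $p>3$, let
$n\geq 3$, and put $\mathcal O:=F[t_1,\dots,t_n]/(t_1^p,\dots,t_n^p)$.
Let $\g=W(n)$ be the Lie algebra of derivations of $\mathcal O$. It is a
simple restricted Lie algebra of dimension $N:=np^n$. Write $Z(\g)$ for the
center of $U(\g)$ and $Z_p(\g)$ for the $p$-center, which is the polynomial
algebra generated by the elements $x^p-x^{[p]}$ for $x\in\g$.
By Zassenhaus \cite{Z}, $Z(\g)$ is a finite extension of $Z_p(\g)$.

For the Lie algebra of a reductive group, the corresponding extension is
described (under mild hypotheses) by Veldkamp's theorem \cite{V}. It is an old
problem to do the same for the simple Lie algebras of Cartan type. For $W(1)$
the answer goes back to Jakovlev \cite{J} and Ermolaev \cite{E}.
Dzhumadil'daev \cite{D} constructed some central elements in higher rank,
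Krylyuk \cite{K} studied the index, and Skryabin \cite{S1,S2} investigated the
invariants and representations of the Poisson algebra. Very recently, Ma and
Premet \cite{MP} obtained a presentation of the center for $W(2)$, and proved
that its smooth locus is the Azumaya locus; see also \cite{Ma} for partial
results on the Melikian algebra. As far as we know, neither $Z(\g)$ nor the
invariant algebra $S(\g)^{\g}$ has been described for any $n\geq 3$. In this
article we describe both of them for all such $n$.

The generators are built from a little differential geometry.
Let $\int f$ be the coefficient of $(t_1\cdots t_n)^{p-1}$ in $f\in\mathcal O$.
Identify $\g^*$ with the space of $1$-forms $\alpha=\sum_i\alpha_i\,dt_i$ by
the pairing $\int\alpha(x)$, and $S(\g)$ with $F[\g^*]$. Set
$$
R:=\mathcal O[\tau]/(\tau^p-1),\qquad E:=\tau\partial_\tau,\qquad
\nu:=\tau^{-2}d\tau\wedge dt_1\wedge\cdots\wedge dt_n.
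$$
We regard $x\in\g$ as the derivation $x+(\dv x)E$ of $R$. Given
$\alpha\in\g^*$, put $\theta:=\tau\alpha$ and $\Omega:=d\theta$. Let
$\Omega^{[k]}$ be the divided power $\Omega^k/k!$; its coefficients are
Pfaffians, so it makes sense for all $k$. With $m:=\lfloor n/2\rfloor$, define
a derivation $v$ of $R$, and for odd $n$ an element $P\in R$, by
\begin{equation}\label{vdef}
\begin{aligned}
&\Omega^{[m+1]}=P\nu,\quad \iota_v\nu=-dP\wedge\Omega^{[m]}
&&\text{if $n=2m+1$,}\\
&\iota_v\nu=\Omega^{[m]}&&\text{if $n=2m$.}
\end{aligned}
\end{equation}
Then $v$ is a homogeneous polynomial function of $\alpha$. Its degree is
$\delta:=n$ for odd $n$ and $\delta:=m$ for even $n$. Put
$$
v_k:=v^{p^k}\quad(k\geq 0),\qquad H_k:=\theta(v_k)\quad(k\geq 1).
$$
For $b\in\{0,\dots,p-1\}^m$ write $|b|:=\sum_k b_k$,
$H^b:=H_1^{b_1}\cdots H_m^{b_m}$, and $\partial_kH^b$ for the formal
derivative of this monomial with respect to $H_k$. Let $I$ be the set of pairs
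$(a,b)$ such that $(m+2)a+|b|\equiv 1\pmod p$, where
$$
a\in\{0,2,3,\dots,p-1,p+1\}\ \text{ if $n$ is odd},\qquad
a\in\{0,1\}\ \text{ if $n$ is even}.
$$
Thus $r:=|I|$ equals $p^m$ for odd $n$ and $2p^{m-1}$ for even $n$.
For $(a,b)\in I$, define
\begin{equation}\label{Xdef}
X_{a,b}:=
\begin{cases}
aP^{a-2}H^b\,v+\sum_{k=1}^mP^a(\partial_kH^b)\,v_k&\text{if $n$ is odd,}\\
\sum_{k=1}^m(\partial_kH^b)\,v_k&\text{if $n$ is even and $a=0$,}\\
H^b\,v&\text{if $n$ is even and $a=1$,}
\end{cases}
\end{equation}
omitting the first term of the first line when $a=0$.
As a function of $\alpha$, this is homogeneous of degree $d_{a,b}-1$, where
$$
d_{a,b}:=(m+1)a+\sum_{k=1}^mb_k(1+\delta p^k).
$$
We will show in Theorem~\ref{inv} that there are unique polynomials
$c_i\in S(\g)$ such that
\begin{equation}\label{char}
v^{p^{m+1}}=\sum_{i\in I}c_i(\alpha)X_i\qquad\text{for all $\alpha\in\g^*$.}
\end{equation}
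This identity plays the part of the Cayley--Hamilton theorem, so we call the
$c_i$ the {\em characteristic invariants}. Up to order, their degrees are the
numbers $d_i$. For example, for $W(3)$ in characteristic $5$ they are
$4,16,38,60,72$. Although most of the degrees exceed $p$, each $c_i$ has a
well-defined symmetrization $z_i\in U(\g)$; see (\ref{zdef}).

\vspace{2mm}
{\noindent\bf Main Theorem.} {\em
The elements $z_i$ $(i\in I)$ are central, and the monomials
$\prod_{i\in I}z_i^{e_i}$ with $0\leq e_i<p$ form a basis for $Z(\g)$ over
$Z_p(\g)$. Moreover $\gr Z(\g)=S(\g)^{\g}$, and $Z(\g)$ is a complete
intersection.
}
\vspace{2mm}

The plan of the proof is borrowed from Brown and Brundan's treatment \cite{BB}
of centralizers of nilpotent matrices in characteristic zero. One writes down
candidate invariants, finds a slice on which they become coordinate functions,
and passes to the center with the standard filtration. In \cite{BB} a second
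filtration removes most of the terms of a quantum determinant. Here the grading
of $W(n)$ removes the terms which obstruct symmetrization. The idea of reading
off invariants from a relation between iterated $p$th powers comes from Premet
\cite{P} and Skryabin \cite{S1}. The criterion for generation used in $\S$3 is
due to Skryabin \cite{S3}, and the map $\beta$ in $\S$4 is a partially defined
version of Mil'ner's map \cite{Mi,FP}. We give proofs of everything that we
need from these sources.

The hypotheses $p>3$ and $n\geq 3$ are needed for Lemma~\ref{codim} and for the
inequality (\ref{ineq}). We make no claims about $p\leq 3$ or about the other
families of Cartan type.

In $\S$2 we show that the $X_i$ give a basis for a generic coadjoint
stabilizer. In $\S$3 we introduce the slice and use it to compute
$S(\g)^{\g}$. The elements $z_i$ are constructed in $\S$4. Finally $\S$5
contains the proof of the Main Theorem and an application to the Azumaya locus.

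\section{Coadjoint stabilizers}

The algebra $R$ is a truncated polynomial algebra in the $n+1$ variables
$\tau-1,t_1,\dots,t_n$. We write $f(0)$ for the value of a function, form or
derivation $f$ at its closed point, and note that $f^p=f(0)^p$ for $f\in R$.
Let $L_\xi$ denote the Lie derivative along a derivation $\xi$; it satisfies
$L_{\xi^p}=L_\xi^p$. Say that $f$ has {\em weight} $w\in\mathbb F_p$ if
$L_Ef=wf$. Then $\theta$ and $\Omega$ have weight $1$, $\nu$ has weight $-1$,
$P$ has weight $m+2$, and $v$ has weight $2m+3$ or $m+1$ according as $n$ is odd
or even. From now on, all references to $P$ should be ignored when $n$ is even.

A derivation of weight zero has the form $x+fE$ with $x\in W(n)$ and
$f\in\mathcal O$, and its Lie derivative multiplies $\nu$ by $\dv x-f$. So our
copy of $\g$ consists of the derivations of weight zero which preserve $\nu$.
Integration by parts shows that the coadjoint action is
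$x\cdot\alpha=L_x\alpha+(\dv x)\alpha$. On $\theta$ this is just the Lie
derivative along $x+(\dv x)E$. Hence the stabilizer of $\alpha$ is
\begin{equation}\label{stab}
\g_\alpha=\{\xi\in\operatorname{Der}R\mid [E,\xi]=0,\ L_\xi\nu=0,\
L_\xi\theta=0\}.
\end{equation}
Call $\alpha$ {\em free} if $v_0(0),v_1(0),\dots,v_m(0)$ are linearly
independent. The free forms make up an open subset $\mathcal U$ of $\g^*$. This
section is devoted to the following result.

\begin{Theorem}\label{basis}
If $\alpha$ is free then the $X_i$ $(i\in I)$ form a basis for $\g_\alpha$.
\end{Theorem}

We prepare for the proof with three lemmas.

\begin{Lemma}\label{frame}
Let $A$ be a truncated polynomial algebra in $s$ variables, and let
$\xi_1,\dots,\xi_s$ be derivations of $A$ which are linearly independent at the
closed point. Then the functionals
$f\mapsto(\xi_s^{e_s}\cdots\xi_1^{e_1}f)(0)$ with $0\leq e_j<p$ form a basis
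for $A^*$.
\end{Lemma}

\begin{proof}
Choose generators of the maximal ideal whose differentials at $0$ are dual to
the $\xi_j(0)$. The matrix of values of the functionals on the monomials in
these generators is triangular with respect to total degree, with diagonal
entries $e_1!\cdots e_s!$.
\end{proof}

\begin{Lemma}\label{in}
For any $\alpha$, the derivation $v$ annihilates $P$ and all the $H_k$, and the
derivations $v_k$ $(k\geq 1)$ and $X_i$ $(i\in I)$ belong to $\g_\alpha$.
Moreover, $\theta(X_{a,b})=P^aH^b$ for odd $n$, while $\theta(X_{0,b})=H^b$ and
$\theta(X_{1,b})=0$ for even $n$.
\end{Lemma}

\begin{proof}
The form $\iota_v\nu$ is closed, so $L_v\nu=0$. Also $dP\wedge\iota_v\nu=0$,
so $v(P)=0$. The usual expansions of a Pfaffian give
\begin{equation}\label{ham}
\iota_v\Omega=-P\,dP\quad\text{($n$ odd)},\qquad
\iota_v\Omega=0\quad\text{($n$ even)}.
\end{equation}
Since $\theta=\iota_E\Omega$, an equation $\iota_\xi\Omega=-dK$ implies that
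$\theta(\xi)=E(K)$ and $L_\xi\theta=d(E(K)-K)$. Hence $L_v\theta$ is a scalar
multiple of $P\,dP$ for odd $n$, and is zero for even $n$. In both cases
$L_v^2\theta=0$. As $v$ is a weight vector, we also have $(\ad v)^2E=0$.
By (\ref{stab}) it follows that $v_k\in\g_\alpha$ for $k\geq 1$.
Consequently $H_k$ has weight $1$, and
\begin{equation}\label{hamk}
\iota_{v_k}\Omega=-dH_k,\qquad v(H_k)=(L_v\theta)(v_k)=0.
\end{equation}

The coefficients in (\ref{Xdef}) are therefore annihilated by every $v_k$, so
$X_i$ preserves $\nu$. The congruence in the definition of $I$ says that $X_i$
has weight zero. By (\ref{ham})--(\ref{hamk}) we have $\iota_{X_i}\Omega=-dK$,
where $K$ is the function claimed to equal $\theta(X_i)$. Since $E(K)=K$, we get
$\theta(X_i)=K$ and $L_{X_i}\theta=0$.
\end{proof}

\begin{Lemma}\label{first}
If $\alpha$ is free then $dP,dH_1,\dots,dH_m$ are linearly independent at $0$,
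and the monomials in $P,H_1,\dots,H_m$ with all exponents less than $p$ form a
basis for the kernel of $v$ on $R$.
\end{Lemma}

\begin{proof}
If $n$ is odd and $P(0)\neq 0$ then $\Omega(0)$ is non-degenerate, and the first
assertion follows from (\ref{ham})--(\ref{hamk}). Otherwise, the condition
$v(0)\neq0$ shows that $\Omega(0)$ has rank $2m$. For even $n$ its radical is
spanned by $v(0)$. For odd $n$ its radical is a plane on which $dP$ is non-zero,
and the kernel of $dP$ on this plane is spanned by $v(0)$; recall also that
$dP(v_k)=0$. In both cases $v_1(0),\dots,v_m(0)$ are independent modulo the
radical. So $dH_1,\dots,dH_m$ are independent at $0$ and vanish on the radical.
This proves the first assertion.

It follows that the $p^{n-m}$ given monomials are linearly independent. An
element of $\ker v$ is killed by $v_0,\dots,v_m$, so Lemma~\ref{frame} shows
that $\dim\ker v\leq p^{(n+1)-(m+1)}$.
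\end{proof}

We turn to the proof of Theorem~\ref{basis}. Call $\alpha$ {\em degenerate} if
$n$ is odd and $P(0)=0$. In that case $P^p=0$, so that
$X_{p+1,b}=P^{p-1}H^bv$. If $n$ is odd and $\alpha$ is not degenerate then
$P^{p+1}$ is a non-zero scalar multiple of $P$.

Suppose that a linear combination of the $X_i$ vanishes. Apply $\theta$ and use
Lemmas~\ref{in}--\ref{first}. This shows that all the coefficients are zero,
except possibly those of the $X_{1,b}$ when $n$ is even, or of the $X_{p+1,b}$
when $\alpha$ is degenerate. These are multiples of $v$ by distinct basis
monomials, and $v(0)\neq 0$. So the $X_i$ are linearly independent.

Now take $x\in\g_\alpha$ and put $K:=\theta(x)$, so that $\iota_x\Omega=-dK$.
As $x$ preserves $\theta$ and $\nu$, it annihilates $P$ and commutes with $v$.
Hence $v(K)=(L_v\theta)(x)=0$, and $K$ is a linear combination of the basis
monomials of weight $1$. If $\alpha$ is degenerate, no monomial $PH^b$ occurs in
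$K$. Indeed, $dK\wedge\Omega^{[m]}=-P\iota_x\nu$ and
$dH_k\wedge\Omega^{[m]}=-P\iota_{v_k}\nu$ are divisible by $P$, while
$dP\wedge\Omega^{[m]}$ is non-zero at $0$; so the formal derivative
$\partial K/\partial P$ lies in $PR$. In all cases, then, we can subtract a
linear combination of the $X_i$ from $x$ to arrange that $K=0$ and
$\iota_x\Omega=0$.

If $n$ is odd and $\alpha$ is not degenerate, this forces $x=0$. Otherwise
(\ref{vdef}) gives $\iota_x\iota_v\nu=0$, so $x=fv$ for some $f\in R$.
Here $v(f)=0$ because $[v,x]=0$, and the weight of $f$ is opposite to that of
$v$. For even $n$ this means that $x$ is a combination of the $X_{1,b}$. For odd
$n$ we also have $fP=0$ by (\ref{ham}), so $x$ is a combination of the
$X_{p+1,b}$. The theorem is proved.

\section{The invariants $c_i$}

Let $S(\g)^p$ denote the subalgebra of $p$th powers in $S(\g)$. Our next aim is
the commutative half of the Main Theorem.

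\begin{Theorem}\label{inv}
There are unique $c_i\in S(\g)$ satisfying {\rm(\ref{char})}. They are
homogeneous and $\g$-invariant, and their differentials are linearly independent
at every point of $\mathcal U$. The monomials $\prod_ic_i^{e_i}$ with
$0\leq e_i<p$ form a basis for $S(\g)^{\g}$ over $S(\g)^p$.
\end{Theorem}

The proof depends on a family of forms for which everything can be computed.
Fix $\gamma\in\{0,1\}$. Let $\mathfrak a$ be the abelian restricted Lie algebra
with basis $\xi_0,\dots,\xi_m$ such that $\xi_l^{[p]}=\xi_{l+1}$ for $l<m$ and
$\xi_m^{[p]}=\gamma\xi_0$. The dual $Q$ of its restricted enveloping algebra is
a truncated polynomial algebra in variables $q_0,\dots,q_m$. The $\xi_l$ act on
$Q$ as commuting derivations, with $\xi_l(0)=\partial/\partial q_l$. The dual
$1$-forms $\omega_0,\dots,\omega_m$ are closed. When $\gamma=0$, the algebra $Q$
is graded in such a way that $q_l$ and $\omega_l$ have degree $p^l$.

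Fix also $k\in\{1,\dots,m\}$. Rename the variables $t_1,\dots,t_n$ as
$q_0,\dots,q_m$, $y_l$ $(1\leq l\leq m,\ l\neq k)$ and, if $n$ is odd, $y_0$.
Put
$$
J_k:=\tau,\qquad J_l:=\tau y_l\quad(1\leq l\leq m,\ l\neq k),\qquad
\Gamma:=\tau^{m+2}y_0,
$$
the last only for odd $n$. We work over the dual numbers $F[\eps]$.
For $s=(s_i)\in F[\eps]^I$, define
$$
\begin{aligned}
h&:=\textstyle\sum s_{a,b}\Gamma^aJ^b,&
\rho&:=\textstyle\sum a\,s_{a,b}\Gamma^{a-2}J^b&&\text{if $n$ is odd,}\\
h&:=\textstyle\sum s_{0,b}J^b,&
\rho&:=\textstyle\sum s_{1,b}J^b&&\text{if $n$ is even.}
\end{aligned}
$$
Let $s^\circ\in F^I$ be the point with one non-zero coordinate for which
$\rho=\tau^{-2m-3}$ and $h=\frac12\tau y_0^2$ ($n$ odd), or
$\rho=\tau^{-m-1}$ and $h=0$ ($n$ even). For $s\equiv s^\circ\pmod\eps$, set
$$
\theta':=h\omega_0+\sum_{l=1}^mJ_l\omega_l,\qquad
\nu':=\rho\,d\Gamma\wedge\omega_0\wedge\prod_{l=1}^m(dJ_l\wedge\omega_l),
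$$
where the factor $d\Gamma$ is left out for even $n$. Then $\theta'=\tau\alpha'$
for a $1$-form $\alpha'$ on $\mathcal O[\eps]$, and $\nu'=f\nu$ with
$f\in\mathcal O[\eps]$. Modulo $\eps$ we have $f(0)=\pm1$, and we order the
variables so that the sign is $+$. Then $f^p=1$. The automorphism of $R[\eps]$
which fixes $\mathcal O[\eps]$ and sends $\tau\mapsto f\tau$ commutes with $E$,
and it carries $(\theta',\nu')$ to $(\tau f\alpha',\nu)$. The forms
$\alpha(s):=f\alpha'$ make up our slice.

\begin{Lemma}\label{slice}
The form $\alpha(s^\circ)$ is free, and at $\alpha(s)$ we have
$v_{m+1}=\gamma\sum_is_iX_i$.
\end{Lemma}

\begin{proof}
We may compute with $(\theta',\nu')$ in place of $(\theta,\nu)$. Let $h_l$ be
the formal derivative of $h$ with respect to $J_l$. Then
$$
d\theta'=\Gamma\rho\,d\Gamma\wedge\omega_0+
\sum_{l=1}^mdJ_l\wedge(\omega_l+h_l\omega_0),
$$
the first term being absent for even $n$. From (\ref{vdef}) we read off that
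$P=\Gamma$ and
\begin{equation}\label{vmodel}
v=\rho^{-1}\Big(\xi_0-\sum_{l=1}^mh_l\xi_l\Big).
\end{equation}
The coefficients here are annihilated by all the $\xi_l$, and $\rho^p=1$ and
$h_l^p=0$. Hence $v^p=\xi_1$. It follows that $v_l=\xi_l$ and $H_l=J_l$ for
$1\leq l\leq m$, which proves freeness, and that $v_{m+1}=\gamma\xi_0$. Finally
(\ref{vmodel}) says that $\xi_0=\rho v+\sum_lh_lv_l$, and this equals
$\sum_is_iX_i$.
\end{proof}

\begin{Lemma}\label{codim}
The complement of $\mathcal U$ has codimension at least two in $\g^*$.
\end{Lemma}

\begin{proof}
The complement is a proper closed subset. It is stable under scalars and under
linear substitutions in $t_1,\dots,t_n$, since these only rescale $\nu$. So a
component of codimension one would be defined by a homogeneous polynomial
$\phi$ of degree $d>0$ on which $GL_n(F)$ acts by a power $\det^w$.

Take $\gamma=0$ and $s=s^\circ$ above. Then $f=1$, because $f$ is homogeneous of
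degree zero in $Q$. For each $k=1,\dots,m$ we obtain a free form
$$
\alpha^{(k)}=\omega_k+\sum_{1\leq l\leq m,\ l\neq k}y_l\omega_l+
\tfrac12y_0^2\omega_0,
$$
without the last term for even $n$. Give $q_l$, $y_l$ $(l\geq 1)$ and $y_0$ the
degrees $p^l$, $p^k-p^l$ and $(p^k-1)/2$. Then $\alpha^{(k)}$ is homogeneous of
degree $p^k$. The sum $\sigma_k$ of the degrees of the variables is $1+mp^k$ for
even $n$ and $(1+np^k)/2$ for odd $n$. Since $\phi(\alpha^{(k)})\neq 0$, acting
with the corresponding one-parameter subgroup gives $dp^k=w\sigma_k$. The
numbers $\sigma_k/p^k$ are distinct, so this is absurd if $m\geq 2$.

If $m=1$ then $n=3$, and we use in addition the form
$\alpha^{(0)}:=\omega_0+y\omega_1$ in the variables $q_0,q_1,y$. It has
$P=\pm\tau^3$, $v=3\tau^5\xi_0$ and $v_1=3\xi_1$, so it is free. It is
homogeneous of degree $1$ when $y$ has degree $1-p$, and then $\sigma_0=2$. As
$\sigma_0\neq\sigma_1/p$, we again have a contradiction.
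\end{proof}

We can now prove Theorem~\ref{inv}. By Theorem~\ref{basis} and
Lemma~\ref{codim}, any polynomial map $Y:\g^*\to\g$ with
$Y(\alpha)\in\g_\alpha$ for all $\alpha$ can be written uniquely as
$\sum_if_iX_i$ with $f_i\in S(\g)$. Indeed, the $f_i$ are regular on
$\mathcal U$, hence on $\g^*$. Taking $Y=v_{m+1}$ defines the $c_i$, and shows
that they are homogeneous. The identity (\ref{char}) remains valid over
$F[\eps]$. For $x\in\g$, the automorphism $1+\eps x$ of $R[\eps]$ preserves $E$
and $\nu$, so it transports this identity from $\alpha$ to
$\alpha+\eps\,x\cdot\alpha$. Therefore the $c_i$ are invariant.

Define an involution $i\mapsto i^*$ of $I$ by replacing each $b_k$ by $p-1-b_k$,
and $a$ by $p+1-a$ ($n$ odd) or $1-a$ ($n$ even). Summing a geometric series
shows that $d_i+d_{i^*}=\delta p^{m+1}+1$. Hence $\deg c_i=d_{i^*}$. Since $c_i$
is invariant, its differential at $\alpha$ lies in $\g_\alpha$, so
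$dc_i=\sum_jM_{ij}X_j$ with $M_{ij}\in S(\g)$ homogeneous of degree
$d_{i^*}-d_j$. Thus $\det M$ is a constant. Lemma~\ref{slice} with $\gamma=1$
gives
$$
c_i(\alpha(s))=s_i\qquad\text{for all $s\equiv s^\circ\pmod\eps$}.
$$
So the $dc_i$ are linearly independent at $\alpha(s^\circ)$. It follows that
$\det M\neq 0$, and that the $dc_i$ are independent throughout $\mathcal U$.

Take $\alpha\in\mathcal U$, and choose $u_1,\dots,u_{N-r}\in\g$ which complete
the $c_i$ to a system of local coordinates at $\alpha$. The monomials in these
$N$ coordinates with exponents less than $p$ form a basis for the local ring at
$\alpha$ over its subring of $p$th powers. By Theorem~\ref{basis}, the
derivations $\ad x$ $(x\in\g)$ span a space of dimension $N-r$ over $F(\g^*)$.
They kill the $c_i$, so this space is the span of the $\partial/\partial u_j$.
Hence any $\phi\in S(\g)^{\g}$ is equal to $\sum_e\phi_e^p\prod_ic_i^{e_i}$, with
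$0\leq e_i<p$, for unique rational functions $\phi_e$, and these are regular at
$\alpha$. By uniqueness they do not depend on $\alpha$. Lemma~\ref{codim} now
shows that they are polynomials, which completes the proof.

\section{The central elements $z_i$}

Recall the standard grading $\g=\g_{-1}\oplus\cdots\oplus\g_T$, in which
$t^e\partial_j$ has degree $|e|-1$ and $T:=n(p-1)-1$. For an integer $c$, call a
sequence $(x_1,\dots,x_d)$ of homogeneous elements of $\g$ {\em $c$-admissible}
if the sum of the degrees in every subsequence of length at least $p$ is greater
than $c$. Let $U_c\subseteq U(\g)$ and $S_c\subseteq S(\g)$ be the spans of the
products $x_1\cdots x_d$ of $c$-admissible sequences. In this section we
establish the following.

\begin{Theorem}\label{lift}
For each $i\in I$ there is an element $z_i\in Z(\g)\cap U_{T+1}$ whose symbol in
$\gr U(\g)=S(\g)$ is $c_i$.
\end{Theorem}

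For $1\leq d<p$, let $\pi(x_1,\dots,x_d)$ be the multilinear component of
$\log(e^{x_1}\cdots e^{x_d})$. By Dynkin's formula this is a Lie polynomial with
coefficients in $\mathbb Z[1/d!]$, so it can be evaluated in $\g$. In
characteristic zero it is the image of the product $x_1\cdots x_d$ under the
canonical projection from an enveloping algebra onto its Lie algebra. So it
satisfies the universal identity
\begin{equation}\label{swap}
\pi(\dots,x,x',\dots)-\pi(\dots,x',x,\dots)=\pi(\dots,[x,x'],\dots).
\end{equation}
For $d\geq p$ we set $\pi(x_1,\dots,x_d):=0$.

\begin{Lemma}\label{sym}
There is a linear isomorphism $\beta:U_T\to S_T$ such that
\begin{equation}\label{beta}
\beta(x_1\cdots x_d)=\sum_{\mathcal P}\prod_{B\in\mathcal P}\pi(x_B)
\end{equation}
for every $T$-admissible sequence. Here $\mathcal P$ runs over the set
partitions of $\{1,\dots,d\}$, and $x_B$ is the subsequence indexed by $B$. The
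map $\beta$ preserves symbols and sends $U_{T+1}$ onto $S_{T+1}$. If
$\phi\in S_{T+1}$ is invariant then $\beta^{-1}(\phi)$ is central.
\end{Lemma}

\begin{proof}
The property of being $c$-admissible is preserved on permuting the terms, on
passing to a subsequence, and on replacing two terms by their bracket. So the
usual straightening process shows that $U_c$ has a basis of ordered
$c$-admissible monomials. It also shows that $U_c$ is presented by
multilinearity together with the relations
$\cdots xx'\cdots-\cdots x'x\cdots=\cdots[x,x']\cdots$ for $c$-admissible
sequences.

The identity (\ref{swap}) holds for $T$-admissible sequences of any length $d$.
This is clear unless $d=p$. In that case the left side is zero by definition,
and the right side is an element of $\g$ of degree greater than $T$, so it is
zero too. Now interchange two adjacent terms $x,x'$ in (\ref{beta}). Partitions
which separate them are unaffected, and by (\ref{swap}) the others contribute
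$\beta(\cdots[x,x']\cdots)$ to the difference. Hence $\beta$ is well defined.
It maps $U_c$ into $S_c$ for $c\geq T$, and it sends a monomial to the same
monomial plus shorter ones. So it is an isomorphism $U_c\to S_c$ preserving
symbols.

For $x\in\g$, the derivation $\ad x$ lowers degrees by at most one, so it maps
$U_{T+1}$ to $U_T$. As $\pi$ is given by Lie polynomials, we have
$\beta([x,z])=(\ad x)\beta(z)$ for $z\in U_{T+1}$. The last assertion follows.
\end{proof}

It remains to show that $c_i\in S_{T+1}$. Consider the generic form
$\alpha=\sum_{j,e}\alpha_{j,e}t^e\,dt_j$. Its coefficient $\alpha_{j,e}$, viewed
as a linear function on $\g^*$, is a standard basis vector of $\g$ of degree
$T-|e|$. Put $o:=2$ for odd $n$ and $o:=1$ for even $n$, and let
$$
\ell:=m(p-1)+o,\qquad C:=(m+o)(p-1).
$$
Define the {\em height} $\hgt\phi$ of $\phi\in S(\g)$ to be its degree as a
polynomial when the variable $\alpha_{j,e}$ is given degree $\max(|e|-\ell,0)$.
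Extend this to the field $\mathbb K:=F(\g^*)$ by
$\hgt(\phi/\psi):=\hgt\phi-\hgt\psi$.

\begin{Lemma}\label{height}
We have $\hgt c_i\leq C$ for all $i\in I$.
\end{Lemma}

\begin{proof}
Let $R_c$ be the set of elements $\sum f_{e,j}t^e\tau^j$ of $R\otimes\mathbb K$
such that $\hgt f_{e,j}\leq|e|+c$ for all $e$ and $j$. Then
$R_cR_{c'}\subseteq R_{c+c'}$, and $\hgt f(0)\leq c$ for $f\in R_c$. We take the
components of derivations and forms with respect to the frame
$E,\partial_1,\dots,\partial_n$. A derivation with components in $R_0$ maps
$R_c$ into $R_{c+1}$. If $f\in R_0\cap(R\otimes S(\g))$ and $f(0)\neq 0$, then
$f(0)$ has height exactly zero, so $f^{-1}=f^{p-1}/f(0)^p$ belongs to $R_0$.

All derivatives of order at most $\ell$ of the components of $\alpha$ lie in
$R_0$. The components of $v$ are polynomials in $\tau$ and in derivatives of
order at most $o$. For any derivation $\xi$ we have $\xi^p(f)=\xi^{p-1}(\xi f)$,
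so passing from $\xi$ to $\xi^p$ raises this order by at most $p-1$. Therefore
the components of $v_0,\dots,v_m$ lie in $R_0$. So do $P,H_1,\dots,H_m$ and, by
(\ref{hamk}), the components of their differentials. Applying the formula for
$\xi^p$ to $\xi=v_m$ shows that the components of $v_{m+1}$ lie in $R_{p-1}$.

The generic form is free. By Lemma~\ref{first} we can invert a minor of the
Jacobian matrix of the $n-m$ functions $P,H_1,\dots,H_m$. This produces
derivations $D_1,\dots,D_{n-m}$, with components in $R_0$, which act as the
formal partial derivatives on polynomials in these functions. Suppose that
$K\in R_{p-1}$ is such a polynomial, with exponents less than $p$ and
coefficients $\kappa_e\in\mathbb K$. Then $(D^eK)(0)$ has height at most
$(p-1)+(n-m)(p-1)=C$. It is equal to $e!\,\kappa_e$ plus a combination of the
$\kappa_{e'}$ with $|e'|>|e|$, in which the coefficients have height at most
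zero. By downward induction, $\hgt\kappa_e\leq C$ for all $e$.

Apply this to $K=\theta(v_{m+1})$. For odd $n$ we have
$K=\sum c_{a,b}P^aH^b$ by (\ref{char}) and Lemma~\ref{in}. Here
$P^{p+1}=P(0)^pP$, and $P(0)$ is non-zero of height zero, so the lemma follows.
For even $n$ we have $K=\sum c_{0,b}H^b$, which deals with the $c_{0,b}$. By
inverting a minor of the matrix of components of $v_0,\dots,v_m$, we find a
$1$-form $\eta$ with components in $R_0$ such that $\eta(v)=1$ and
$\eta(v_k)=0$ for $1\leq k\leq m$. Taking
$K=\eta(v_{m+1})=\sum c_{1,b}H^b$ deals with the $c_{1,b}$.
\end{proof}

Now we can finish the proof of Theorem~\ref{lift}. A basis vector of $\g$ of
height $j$ has degree at least $T-\ell-j$, and $T-\ell>0$. By
Lemma~\ref{height}, any $p$ or more of the factors of a monomial of $c_i$ have
total degree at least $p(T-\ell)-C$. Moreover,
\begin{equation}\label{ineq}
p(T-\ell)-C-(T+1)=
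\begin{cases}
(m+1)(p-1)(p-3)-3p&\text{if $n$ is odd,}\\
m(p-1)(p-3)-3p+1&\text{if $n$ is even.}
\end{cases}
\end{equation}
Since $n\geq 3$, this is at least $2p^2-11p+6$, which is positive for $p\geq 5$.
Hence $c_i\in S_{T+1}$. By Lemma~\ref{sym}, the element
\begin{equation}\label{zdef}
z_i:=\beta^{-1}(c_i)
\end{equation}
has all the required properties.

\section{Proof of the main theorem}

Give $Z(\g)$ and $Z_p(\g)$ the filtrations induced by the standard filtration of
$U(\g)$. Then $\gr Z_p(\g)=S(\g)^p$ and $\gr Z(\g)\subseteq S(\g)^{\g}$. By
Theorem~\ref{lift}, the monomials $\prod_iz_i^{e_i}$ with $0\leq e_i<p$ are
central. By Theorem~\ref{inv}, their symbols form a basis for $S(\g)^{\g}$ over
$S(\g)^p$. So $\gr Z(\g)=S(\g)^{\g}$, and induction on the filtered degree shows
that these monomials form a basis for $Z(\g)$ over $Z_p(\g)$.

Expanding each $z_i^p$ in this basis gives $r$ relations between the $N+r$
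generators of $Z(\g)$. Since $c_i^p\in S(\g)^p$, the $i$th relation expresses
$z_i^p$ as an element of $Z_p(\g)$ plus terms of lower filtered degree. The
algebra defined by these relations is therefore spanned over $Z_p(\g)$ by the
monomials above, so it is $Z(\g)$. As $\dim Z(\g)=N$, we conclude that $Z(\g)$
is a complete intersection. This proves the Main Theorem.

We end with an application, which extends to $n\geq 3$ a result proved for
$W(2)$ in \cite{MP}; a similar degeneration argument appears in \cite{T}. The
Main Theorem shows that $U(\g)$ has rank $p^{N-r}$ over $Z(\g)$. So the Azumaya
locus consists of the maximal ideals $\mathfrak m$ of $Z(\g)$ for which
$U(\g)/\mathfrak mU(\g)$ is a matrix algebra of size $p^{(N-r)/2}$.

\begin{Corollary}
The Azumaya locus of $U(\g)$ coincides with the smooth locus of $Z(\g)$.
\end{Corollary}

\begin{proof}
We use \cite[Theorem 3.8]{BG}. It states that the two loci coincide for any
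prime Noetherian ring which is finite over its center, Auslander-regular,
Macaulay, and Azumaya at all primes of height one of the center. The ring
$U(\g)$ has all of these properties except possibly the last. So it is enough to
show that the complement of the Azumaya locus has codimension at least two.

The Rees algebras of $U(\g)$ and $Z(\g)$ are free of ranks $p^N$ and $p^r$ over
that of $Z_p(\g)$. For $(\alpha,\hbar)\in\g^*\times F$, let $A$ and $B$ be their
fibers at the point where $x^p-\hbar^{p-1}x^{[p]}$ takes the value
$\langle\alpha,x\rangle^p$ for all $x\in\g$; compare \cite{PS}. Consider the
following conditions.
\begin{itemize}
\item[(a)] The $B$-module $A$ is generated by $p^{N-r}$ elements.
\item[(b)] The subalgebra $M$ of $\End_B(A)$ generated by the left
multiplications and the derivations $\ad x$ $(x\in\g)$ has dimension at least
$p^{2N-r}$.
\end{itemize}
Both conditions are open and invariant under scaling $(\alpha,\hbar)$.

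Suppose that $\hbar=0$ and $\alpha\in\mathcal U$. Then $A$ is a truncated
polynomial algebra in $N$ variables, and (a) holds because the $dc_i$ are
independent at $\alpha$. By Theorem~\ref{basis}, some $N-r$ of the derivations
$\ad x$ are independent at $\alpha$. By Lemma~\ref{frame} and Nakayama's lemma,
the ordered monomials in them with exponents less than $p$ are part of an
$A$-basis for $\End_F(A)$. So (b) holds as well.

The set where (a) or (b) fails is thus a closed cone. By Lemma~\ref{codim} it
meets the hyperplane $\hbar=0$ in dimension at most $N-2$. Hence it also meets
the hyperplane $\hbar=1$ in dimension at most $N-2$. At every other point with
$\hbar=1$, condition (a) makes $A$ a free $B$-module of rank $p^{N-r}$. Then
$\dim\End_B(A)=p^{2N-r}$, so (b) shows that $A\otimes_BA^{\mathrm{op}}$ maps onto
$\End_B(A)$. Therefore $A$ is an Azumaya algebra of rank $p^{N-r}$ over $B$, and
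all the maximal ideals of $Z(\g)$ over such a point lie in the Azumaya locus.
\end{proof}

\end{document}
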